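\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\G{{\mathbf G}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\la{\lambda}
\def\fa{{\mathfrak a}}
\def\fc{{\mathfrak c}}
\def\fg{{\mathfrak g}}
\def\CP{{\cal P}}
\def\CW{{\cal W}}
\def\bs{\backslash}
\def\vol{{\rm vol}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Counting compact flats by volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\bigskip

{\bf Introduction}

Let $X$ be a symmetric space of noncompact type and rank $r\ge 2$, and let $\Ga$ be an irreducible lattice of isometries of $X$. A maximal flat $F$ is periodic if its stabilizer $\Ga_F$ acts cocompactly on it. Up to the Weyl group, such flats are the compact orbits of a maximal split torus. Let $N(V)$ be the number of periodic flats modulo $\Ga$ with $\vol(\Ga_F\bs F)\le V$. In rank one the growth of $N(V)$ is given by the prime geodesic theorem. We will determine its exponential growth rate in higher rank, and its asymptotics whenever this rate is positive. For this we assume $\Ga$ to be neat, which holds after passing to a subgroup of finite index.

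The answer is given in terms of certain centralizers $H$, the walls of rank one (see sect.~\ref{walls}). To such a wall belongs a totally geodesic subspace $\R^{r-1}\times Y$ of $X$, with $Y$ of rank one. Its quotient is a bundle of flat tori, of volume $v(H)$ say, over a finite volume quotient $M_H$ of $Y$. With $h(Y)$ the volume entropy of $Y$ we call
$$
\delta(H):=\frac{h(Y)}{v(H)}
$$
the exponent of the wall. Let $\pi_H(L)$ count the prime closed geodesics of length at most $L$ in $M_H$. Our counting formula says that for every $\eta>0$
$$
N(V)=\sum_{[H],\ \delta(H)>\eta}\pi_H\big(V/v(H)\big)+O(e^{\eta V}),
$$
and that the sum is finite. So if $\delta$ is the largest exponent and $\kappa$ is the number of conjugacy classes of walls attaining it, then
$$
N(V)\sim\frac{\kappa}{2}\,\frac{e^{\delta V}}{\delta V}.
$$
We show that walls of rank one exist for every $\Ga$, uniform or not, if $X$ is irreducible and neither of type $A$ nor equal to $E_{6(-26)}/F_4$. If there is no such wall, the growth is subexponential. In that case we obtain bounds but no asymptotic formula. They give the order of magnitude $\log N(V)\asymp V^{1/(n-1)}$ for ${\rm SL}_n(\Z)$ and for division algebras over $\Q$ of prime degree $n$.

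The finiteness of $N(V)$ is due to Spatzier \cite{Sp} for compact quotients and to Oh \cite{Oh} in general. For $\R$-split groups the estimates of \cite{ELMV}, sect.~2, give $N(V)\le e^{cV}$. To our knowledge the growth rate has remained open. Flats ordered by their periods are counted in \cite{Sp}, \cite{Dei} and \cite{DL}. In that ordering they equidistribute \cite{DL}, whereas in ours they concentrate on finitely many walls as soon as a wall of rank one exists (sect.~\ref{geom}). The influence of rank one centralizers on torus orbits was first seen by Rees, see \cite{EK}, sect.~9. Our use of successive minima is modelled on the regulator bounds of Remak and Silverman \cite{Sil}.

\section{Arithmetic groups}

Here we fix notation and collect the known results we need. Let $\G$ be a $\Q$-simple adjoint group of real rank $r\ge2$. Put $G=\G(\R)$, which may have compact factors. Let $X$ be its symmetric space, equipped with an invariant metric and a base point $o$. An element of a linear algebraic group is {\bf neat} if its eigenvalues in a faithful representation generate a torsion free group. A group is neat if all its elements are. We will {\bf assume}:
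\begin{itemize}
\item[{\bf (A1)}] $\Ga$ is an arithmetic subgroup of $\G(\Q)$.
\item[{\bf (A2)}] $\Ga$ is neat.
\end{itemize}
By \cite{Mar2} and \cite{Bor} every irreducible lattice of rank at least two has a subgroup of finite index of this kind. If $\Ga'$ has index $i$ in a lattice $\Ga''$, then
$$
N_{\Ga'}(V)\le i\,N_{\Ga''}(V),\qquad N_{\Ga''}(V)\le N_{\Ga'}(iV).
$$
So our statements on the order of magnitude of $\log N(V)$ hold for all irreducible lattices.

\begin{proposition}\label{arith}
A homomorphism of algebraic groups maps neat elements to neat elements. In particular, a neat subgroup of an algebraic group lies in the identity component, and its Zariski closure is connected.

A surjective $\Q$-homomorphism maps arithmetic groups to arithmetic groups. An arithmetic subgroup of a semisimple group is a lattice, and one of a $\Q$-anisotropic reductive group is cocompact.
\end{proposition}

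\prf \cite{Bor}, \S\S 8, 13, 17. \qed

\begin{proposition}\label{tori}
Every connected semisimple $\Q$-group contains a $\Q$-anisotropic torus of the same real rank.
\end{proposition}

\prf \cite{PrR}. See also \cite{PlR}, Chapters 6 and 7. \qed

\begin{proposition}\label{ball}
There is $R>0$ such that every maximal flat of $X$ has a $\Ga$-translate which meets the closed ball $B(o,R)$.
\end{proposition}

\prf \cite{TW}. \qed

\begin{proposition}\label{pgt}
Let $M$ be a manifold of finite volume covered by a rank one symmetric space $Y$ of noncompact type, with volume entropy $h$. The number of unoriented prime closed geodesics in $M$ of length at most $L$ is asymptotic to $e^{hL}/(2hL)$. The average of their normalized length measures converges, on bounded continuous functions, to the normalized volume of $M$.
\end{proposition}

\prf \cite{Mar1} and \cite{Bow} for compact $M$, and \cite{Rob}, Chapter 5, in general. \qed

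\section{Flats and walls}\label{walls}

The maximal flats of $X$ correspond bijectively to the maximal $\R$-split tori of $\G$. For a maximal flat $F$ let $A=A_F$ be the identity component of the real points of its torus, and let $\fa$ be the Lie algebra of $A$. The group $A$ acts simply transitively on $F$, which makes $\fa$ a Euclidean space. The stabilizer of $F$ in $G$ is the normalizer of $A$. The centralizer of $A$ is $K_F\times A$, where $K_F$ is compact and fixes $F$ pointwise. For $g=ka$ in the centralizer put $\tau(g)=\log a$. Note that $a$ is the hyperbolic part of $g$, so $\tau(g)$ depends on $g$ only.

Since the Weyl group is finite, Proposition \ref{arith} gives $\Ga_F=\Ga\cap(K_F\times A)$. As $\Ga$ is discrete and torsion free, $\tau$ maps $\Ga_F$ isomorphically onto a discrete subgroup of $\fa$. So $\Ga_F$ is abelian and consists of semisimple elements. The flat is periodic if and only if $\tau(\Ga_F)$ is a lattice, and then we write $\vol(F)$ for its covolume.

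There is $\sigma>0$ such that every $\ga\ne1$ in $\Ga$ moves every point of $B(o,R)$ by at least $\sigma$. By Proposition \ref{ball} we get, for every maximal flat $F$,
\begin{equation}\label{systole}
|\tau(\ga)|\ge\sigma\qquad\mbox{for all }\ga\in\Ga_F-\{1\}.
\end{equation}

Now let $F$ be periodic and let $\Delta$ be a subgroup of $\Ga_F$. The Zariski closure of $\Delta$ is connected, hence a $\Q$-torus. So the centralizer $H=Z_\G(\Delta)$ is a connected reductive $\Q$-group. It contains $A$ and $\Ga_F$, and its connected center $C$ contains $\Delta$. Let $\fc\subset\fa$ be the Lie algebra of the maximal $\R$-split subtorus of $C$. The real rank of $H/C$ is
$$
s(H):=r-\dim\fc .
$$
If $s(H)\ge1$ we call $H$ a {\bf wall of rank} $s(H)$. The group $\G$ itself is a wall of rank $r$. Let $d=d(\Ga)$ denote the least rank of a wall. We write $\Ga_H=\Ga\cap H$ and $\Ga_C=\Ga\cap C$.

\begin{lemma}\label{center}
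For a wall $H$ the group $\tau(\Ga_C)$ is a lattice in $\fc$. Every subgroup of finite index in $\Ga_C$ has centralizer $H$. The normalizer of $H$ in $\Ga$ is $\Ga_H$.
\end{lemma}

\prf
Suppose $C$ had a nontrivial $\Q$-split subtorus. Then $H$ would have a $\Q$-character $\chi$ which is nontrivial on it, so $|\chi|$ would be nontrivial on $A$. But $|\chi|$ is trivial on the arithmetic group $\Ga_H$ and on the compact group $K_F\cap H$. Hence it is trivial on the lattice $\exp\tau(\Ga_F)$ in $A$, a contradiction. So $C$ is $\Q$-anisotropic and $\Ga_C$ is cocompact in $C(\R)$. This gives the first claim.

From $\Delta\subset\Ga_C\subset C$ we get $H=Z_\G(\Ga_C)=Z_\G(C)$. The Zariski closure of $\Ga_C$ is connected, so it is also the closure of any subgroup of finite index. This gives the second claim. Finally, $H=Z_\G(C)$ is the identity component of the normalizer of $C$, so it contains every neat element which normalizes $H$.
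\qed

Let $v(H)$ be the covolume of $\tau(\Ga_C)$ in $\fc$. We say that a maximal flat $F$, periodic or not, {\bf lies in} $H$ if $A_F\subset H(\R)$. In that case $\fc\subset\fa$ and $\Ga_C\subset\Ga_F$. As $\Ga_F$ is abelian, it follows that $\Ga_F\subset\Ga_H$.

\begin{lemma}\label{unique}
If $F$ lies in the wall $H$, then $\Ga_C=\{\ga\in\Ga_F\,|\,\tau(\ga)\in\fc\}$. In particular, $H$ is determined by $F$ and $\fc$.
\end{lemma}

\prf
The right hand side contains $\Ga_C$ with finite index. So each of its elements has finite order in $H/C$, and lies in $C$ by neatness.
\qed

For a wall of rank one, $\fc$ is the kernel of a root of $\fa$. So the number of walls of rank one in which a given flat lies is at most the number of roots.

Let $H$ be a wall of rank one, and let $x$ be a point on a flat lying in $H$. The Cartan involution at $x$ sends $ka$ to $ka^{-1}$, and these two elements have the same centralizer. So it preserves $H$. Therefore $X_H:=H(\R)x$ is totally geodesic and splits as a Riemannian product
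$$
X_H=\fc\times Y,
$$
where $Y$ is the symmetric space of $H/C$. The group $H(\R)$ acts on the first factor by translations. The maximal $\R$-split tori of $H$ are conjugate under $H(\R)$. So the flats lying in $H$ are precisely the sets $\fc\times\xi$ with $\xi$ a geodesic line in $Y$.

By Proposition \ref{arith} the group $\bar\Ga_H=\Ga_H/\Ga_C$ is a neat arithmetic subgroup of $H/C$. So it acts freely on $Y$, and $M_H:=\bar\Ga_H\bs Y$ has finite volume. Let $\pi_H(L)$ be the number of unoriented prime closed geodesics of length at most $L$ in $M_H$. The {\bf exponent} of $H$ is $\delta(H)=h(Y)/v(H)$. Since the roots of $H$ are among those of $\G$, we have $h(Y)\le h(X)$.

\begin{proposition}\label{pairs}
Let $H$ be a wall of rank one. Consider the pairs $(F,H')$, where $H'$ is $\Ga$-conjugate to $H$ and $F$ is a periodic flat lying in $H'$ with $\vol(F)\le V$. The number of $\Ga$-orbits of such pairs is $\pi_H(V/v(H))$.
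\end{proposition}

\prf
By Lemma \ref{center} we have to count the $\Ga_H$-orbits of such flats $F=\fc\times\xi$ in $X_H$. Since $\Ga_F\subset\Ga_H$, there is an exact sequence
$$
1\to\Ga_C\to\Ga_F\to(\bar\Ga_H)_\xi\to1 .
$$
So $F$ is periodic if and only if $\xi$ projects to a closed geodesic. If $\ell$ is the prime length of that geodesic, the orthogonal projection of $\tau(\Ga_F)$ to the line perpendicular to $\fc$ is generated by a vector of length $\ell$. Hence $\vol(F)=v(H)\,\ell$.
\qed

\begin{lemma}\label{finite}
For every $B>0$ there are only finitely many $\Ga$-conjugacy classes of walls of rank one with $v(H)\le B$. The periodic flats which lie in two different walls of this kind have bounded volume.
\end{lemma}

\prf
By (\ref{systole}) and Minkowski's second theorem there is $B'$, depending only on $B$ and $\Ga$, such that $\tau(\Ga_C)$ contains $r-1$ independent vectors of length at most $B'$. After conjugation, some flat lying in $H$ meets $B(o,R)$. Then the corresponding elements of $\Ga_C$ move $o$ by at most $B'+2R$, so they belong to a fixed finite set. They determine $H$ by Lemma \ref{center}.

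If $F$ lies in two different walls of this kind, their hyperplanes in $\fa$ differ by Lemma \ref{unique}. So $\tau(\Ga_F)$ contains $r$ independent vectors of length at most $B'$, and $\vol(F)\le (B')^r$.
\qed

{\bf Example:} Let $\G$ be the adjoint group of a rational quadratic form $q$ of signature $(n,2)$ with $n\ge3$. Write $q=q_1\oplus q_2$, where $q_1$ is binary, indefinite and anisotropic over $\Q$. The image of ${\rm SO}(q_1)\times{\rm SO}(q_2)$ is a wall of rank one. Here $M_H$ is a hyperbolic manifold of dimension $n-1$. Up to the normalization of the metric, $v(H)$ is the logarithm of a unit in a real quadratic field.

\section{The counting formula}

Let $N_B(V)$ be the number of $\Ga$-classes of periodic flats of volume at most $V$ which lie in no wall $H$ of rank one with $v(H)\le B$.

\begin{proposition}\label{upper}
There is $c>0$ such that for all $V\ge1$ and all $B>0$
$$
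N(V)\le\exp\big(cV^{1/d}\big),\qquad
N_B(V)\le\exp\big(c\sqrt V+cV/B\big).
$$
\end{proposition}

\prf
The constants $c_i$ below depend only on $X$ and $\Ga$. In each class of volume at most $V$ choose a flat $F$ which meets $B(o,R)$. Let $\la_1\le\dots\le\la_r$ be the successive minima of the lattice $\tau(\Ga_F)$. Choose $\ga_1,\dots,\ga_r\in\Ga_F$ such that the vectors $\tau(\ga_i)$ are independent and of length $\la_i$. By (\ref{systole}) and Minkowski's theorem,
\begin{equation}\label{mink}
\la_1\ge\sigma,\qquad \la_1\cdots\la_r\le c_1V .
\end{equation}

Let $H_i$ be the centralizer of $\ga_1,\dots,\ga_i$, with $H_0=\G$, and let $\fc_i\subset\fa$ be the split part of its center. It contains $\tau(\ga_1),\dots,\tau(\ga_i)$, so
$$
s(H_i)\le r-i .
$$
Let $j$ be the least index with $s(H_j)=0$. Then $1\le j\le r$ and $\fc_j=\fa$. So the tuple $(\ga_1,\dots,\ga_j)$ determines $F$. Each of its entries moves $o$ by at most $\la_j+2R$. The number of elements of $\Ga$ which move $o$ by at most $t$ grows at most exponentially in $t$. We conclude that
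\begin{equation}\label{tuples}
\#\{[F]\,|\,\la_j\le t\}\le\exp(c_2(1+t)),
\end{equation}
where the index $j$ depends on $F$.

From (\ref{mink}) we get $\sigma^{j-1}\la_j^{r-j+1}\le c_1V$, hence
\begin{equation}\label{last}
\la_j\le c_3V^{1/(r-j+1)} .
\end{equation}
By the choice of $j$ the group $H_{j-1}$ is a wall, so $d\le s(H_{j-1})\le r-j+1$. Now (\ref{tuples}) and (\ref{last}) give the first estimate.

Next suppose that $F$ is counted by $N_B(V)$. If $j<r$, then $\la_j\le c_3\sqrt V$ by (\ref{last}). If $j=r$, then $H_{r-1}$ is a wall of rank one in which $F$ lies. Its connected center contains $\ga_1,\dots,\ga_{r-1}$, so
$$
B<v(H_{r-1})\le\la_1\cdots\la_{r-1}.
$$
By (\ref{mink}) we get $\la_j=\la_r\le c_1V/B$. The second estimate follows from (\ref{tuples}).
\qed

For $\eta>0$ let $\CW_\eta$ be the set of $\Ga$-conjugacy classes of walls of rank one with $\delta(H)>\eta$. These walls satisfy $v(H)<h(X)/\eta$, so $\CW_\eta$ is finite by Lemma \ref{finite}.

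\begin{theorem}\label{first} (Counting formula, first version)
For every $\eta>0$ we have, as $V\to\infty$,
$$
N(V)=\sum_{[H]\in\CW_\eta}\pi_H\big(V/v(H)\big)+O(e^{\eta V}).
$$
The number of classes of periodic flats of volume at most $V$ which lie in no wall from $\CW_\eta$ is $O(e^{\eta V})$.
\end{theorem}

\prf
Choose $B$ larger than $h(X)/\eta$ and $2c/\eta$. Then $N_B(V)=O(e^{\eta V})$ by Proposition \ref{upper}. By Proposition \ref{pairs} the finite sum
$$
\sum_{[H],\ s(H)=1,\ v(H)\le B}\pi_H\big(V/v(H)\big)
$$
counts the orbits of pairs $(F,H)$, where $H$ is a wall of rank one with $v(H)\le B$ and $F$ is a periodic flat of volume at most $V$ lying in $H$.

A flat which lies in exactly one such wall is counted once. The flats which lie in several have bounded volume by Lemma \ref{finite}. So they form finitely many classes, and each class is counted a bounded number of times. Hence the sum equals $N(V)-N_B(V)+O(1)$. By Proposition \ref{pgt} each term with $\delta(H)\le\eta$ is $O(e^{\eta V})$. Both claims follow.
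\qed

If $d=1$, the finiteness of the sets $\CW_\eta$ shows that there is a largest exponent $\delta=\delta(\Ga)>0$, attained by a finite number $\kappa$ of classes of walls. If $d\ge2$ put $\delta=0$.

\begin{theorem}\label{second} (Counting formula, second version)
We have
$$
\lim_{V\to\infty}\frac{\log N(V)}{V}=\delta .
$$
If there is a wall of rank one, then
$$
N(V)\sim\frac{\kappa}{2}\,\frac{e^{\delta V}}{\delta V}.
$$
\end{theorem}

\prf
If $d=1$, choose $\eta<\delta$ so close to $\delta$ that all walls in $\CW_\eta$ have exponent $\delta$, and apply Theorem \ref{first} and Proposition \ref{pgt}. If $d\ge2$, use Proposition \ref{upper} and note that periodic flats exist by Proposition \ref{tori}.
\qed

For compact quotients the formula can also be written with zeta functions. Put
$$
Z(z)=\prod_{[F]}\big(1-e^{-z\,\vol(F)}\big)^2,\qquad {\rm Re}\,z>\delta .
$$
Let $R_H(z)=\prod(1-e^{-z\ell})$ be the Ruelle zeta function of $M_H$. Here the product runs over the oriented prime closed geodesics and $\ell$ is their length.

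\begin{theorem} (Counting formula, third version)
Suppose $\Ga\bs X$ is compact. Then $Z$ extends meromorphically to ${\rm Re}\,z>0$. On ${\rm Re}\,z>\eta$ it has the same divisor as
$$
\prod_{[H]\in\CW_\eta}R_H\big(v(H)z\big).
$$
\end{theorem}

\prf
The group $\G$ is $\Q$-anisotropic, so each $M_H$ is compact and $R_H$ is meromorphic on $\C$ \cite{Fr}. Let $E(V)$ be the error term in Theorem \ref{first}. It vanishes near $V=0$. For large ${\rm Re}\,z$, integration by parts gives
$$
\log Z(z)-\sum_{[H]\in\CW_\eta}\log R_H\big(v(H)z\big)
=-2z\int_0^\infty\frac{E(V)}{e^{zV}-1}\,dV .
$$
The right hand side is holomorphic for ${\rm Re}\,z>\eta$.
\qed

\section{Existence of walls}

\begin{lemma}\label{commuting}
Suppose $\G$ contains commuting connected semisimple $\Q$-subgroups $J$ and $J'$ of real ranks $1$ and $r-1$. Then there is a wall of rank one.
\end{lemma}

\prf
By Proposition \ref{tori} choose $\Q$-anisotropic tori $T\subset J$ and $T'\subset J'$ of real ranks $1$ and $r-1$. The group $J\cap J'$ is central in $J$, hence finite. So $TT'$ is a $\Q$-anisotropic torus of real rank $r$. Its $\R$-split part defines a flat $F$, and $F$ is periodic because $\Ga\cap TT'$ is cocompact in $(TT')(\R)$.

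The subgroup $\Delta=\Ga\cap T'$ of $\Ga_F$ has rank $r-1$, so its centralizer $H$ has $s(H)\le1$. Since $H$ contains $J$, we also have $s(H)\ge1$.
\qed

Write $\G={\rm Res}_{k/\Q}\G_0$ with $k$ a number field and $\G_0$ absolutely simple. The space $X$ is irreducible if and only if $\G_0$ is noncompact at exactly one archimedean place $w$. By the type of $X$ we then mean the absolute type of $\G_0$, where $D_3$ counts as $A_3$.

\begin{theorem}\label{exist}
Suppose that $X$ is irreducible, not of type $A$ and different from $E_{6(-26)}/F_4$. Then there is a wall of rank one. So the asymptotic formula of Theorem \ref{second} holds.
\end{theorem}

\prf
By Lemma \ref{commuting} it suffices to find commuting semisimple $k$-subgroups $J,J'$ of $\G_0$ whose ranks over $k_w$ are $1$ and $r-1$.

First suppose that $\G_0(k_w)$ is locally isomorphic to ${\rm Sp}(p,q)$, so $r=\min(p,q)$. Then $\G_0$ is isogenous to the unitary group of a hermitian form over a quaternion algebra. Diagonalize the form and pick two basis vectors of opposite signs at $w$. The unitary groups of their span and of its orthogonal complement are ${\rm Sp}(1,1)$ and ${\rm Sp}(p-1,q-1)$ at $w$. Take their images for $J$ and $J'$.

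In the remaining cases let $\fg$ be the Lie algebra of $\G_0$ and let $\CP\subset{\mathbb P}(\fg)$ be the orbit of the highest root line. It is the unique closed orbit, so it is a projective homogeneous variety over $k$. We claim that there is a quadratic extension $L/k$, split at $w$, with $\CP(L)\ne\emptyset$.

We first look at the completions. If $w$ is complex, then $\CP(k_w)\ne\emptyset$. The same holds if $w$ is real. Indeed, the minimal nilpotent orbit meets every noncompact real form other than
$$
{\mathfrak{su}}^*(2n),\quad {\mathfrak{so}}(n,1),\quad {\mathfrak{sp}}(p,q),\quad {\mathfrak f}_{4(-20)},\quad {\mathfrak e}_{6(-26)},
$$
see \cite{Ok}, and none of these can occur here. At the other archimedean places we pass to $\C$. At almost all finite places $\G_0$ is quasi-split, and there $\CP$ has a point. At each remaining finite place $\CP$ has a point over every quadratic extension, by the classification over $p$-adic fields \cite{Ti}:
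\begin{itemize}
\item Groups of type $G_2$, $F_4$, $E_8$, ${}^2E_6$, ${}^3D_4$ and ${}^6D_4$ are quasi-split.
\item Groups of type $C_n$ and $E_7$ split over every quadratic extension.
\item Groups of type $B_n$, $n\ge3$, and the remaining groups of type $D_n$, $n\ge4$, become isogenous over every quadratic extension to special orthogonal groups in at least seven variables. Such a quadratic form has an isotropic plane, and this is a point of $\CP$.
\item A nonsplit inner form of $E_6$ has index ${}^1E_{6,2}^{16}$. In it the vertex belonging to the highest root is distinguished.
\end{itemize}
By weak approximation choose a quadratic field extension $L/k$ which is split at $w$, and nonsplit at the other archimedean places and at the finite places where $\G_0$ is not quasi-split. Then $\CP$ has a point over every completion of $L$. Projective homogeneous varieties over number fields satisfy the Hasse principle \cite{Har}, \cite{Brv}. This proves the claim.

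Having a point, $\CP$ is rational over $L$. So its Weil restriction to $k$ is rational, and the pairs $(x,\bar x)$ with $x\in\CP(L)$ are Zariski dense in $\CP\times\CP$. Here the bar is the conjugation of $L/k$. Choose $x$ such that the Killing form pairs the lines $x$ and $\bar x$ nontrivially. By the Bruhat decomposition there are, over $\bar k$, a maximal torus and an ordering of its roots with $x=\fg_\theta$ and $\bar x=\fg_{-\theta}$, where $\theta$ is the highest root.

Let $J$ be the connected subgroup with Lie algebra $x+\bar x+[x,\bar x]$. Let $Q$ be the subgroup which stabilizes both $x$ and $\bar x$, and let $J'$ be its derived group. These three groups are defined over $k$. The group $Q$ is a Levi factor of the parabolic subgroup stabilizing $x$. The semisimple group $J'$ acts trivially on both lines, so it commutes with $J$.

As $L$ splits at $w$, both lines are defined over $k_w$. So $J$ is split of rank one over $k_w$, and $Q$ has $k_w$-rank $r$. Outside type $A$ the root $\theta$ is a multiple of a fundamental weight. Hence the connected center of $Q$ is the one-dimensional torus with Lie algebra $[x,\bar x]$, which is split over $k_w$. It follows that $J'$ has $k_w$-rank $r-1$.
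\qed

{\bf Example:} The theorem applies to all neat subgroups of finite index in ${\rm Sp}_{2n}(\Z)$, $n\ge2$. Some lattices of type $A$ have walls of rank one as well. The argument given for ${\rm Sp}(p,q)$ also works for the lattices in ${\rm SU}(p,q)$, $p,q\ge2$, which are defined by a hermitian form over a field.

\section{Central simple algebras}

We now show that the first estimate of Proposition \ref{upper} can be sharp when $d\ge2$. Let $D$ be a central simple $\Q$-algebra of degree $n\ge3$ which splits over $\R$, and let $\G={\rm PGL}_1(D)$. So $r=n-1$. The fields in the next proof are a variant of those of Ankeny, Brauer and Chowla \cite{ABC}. Fields of this kind are used in \cite{ELMV} to produce compact orbits of small volume.

\begin{theorem}
There is $c>0$ with $\log N(V)\ge cV^{1/(n-1)}$ for all large $V$. If $n$ is prime, then $d=n-1$ and
$$
\log N(V)\asymp V^{1/(n-1)} .
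$$
\end{theorem}

\prf
Let $m_0$ be the product of the primes at which $D$ ramifies. For a large prime $q$ put $m=m_0q$, and let $\alpha$ be a root of
$$
(x-1)(x-2)\cdots(x-n)=\frac1m .
$$
Put $E_q=\Q(\alpha)$. At a place above a prime $p\,|\,m$ the number $\alpha$ cannot be integral. So all the numbers $\alpha-i$ have the same valuation there, which is $-1/n$ times that of $p$. Hence $E_q$ has degree $n$ and is totally ramified at $p$. At every other finite place the $\alpha-i$ are integral and their product is a unit. Therefore
$$
u_i=\frac{\alpha-i}{\alpha-n},\qquad i=1,\dots,n-1,
$$
are units of $E_q$.

For large $m$ the equation has $n$ real roots $\alpha_j$, and $|\alpha_j-j|\asymp1/m$. So $E_q$ is totally real. With $e_1,\dots,e_n$ the standard basis of $\R^n$, the logarithmic embedding sends $u_i$ to $(e_n-e_i)\log m+O(1)$. These vectors are independent and have length $O(\log q)$.

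The field $E_q$ has local degree $n$ wherever $D$ ramifies, so it embeds in $D$. There are finitely many conjugacy classes of maximal orders in $D$. So we may choose the embedding such that the integers of $E_q$ lie in one of finitely many fixed orders. Hence there is $e\ge1$, independent of $q$, such that the images of all $u_i^e$ lie in $\Ga$. The torus of $E_q$ thus defines a periodic flat $F_q$ with
$$
\vol(F_q)=O\big((\log q)^{n-1}\big).
$$

The class of $F_q$ determines this torus up to conjugacy by $\Ga$, and hence $E_q$ up to isomorphism. The algebraic integer $m\alpha$ has conjugates of size $O(q)$, so the discriminant of $E_q$ is $O(q^{n(n-1)})$. It is divisible by $q$. So a given field arises from a bounded number of primes $q\in[T,2T]$. We conclude that
$$
N\big(c'(\log T)^{n-1}\big)\gg T/\log T
$$
for some $c'>0$, which is the first claim.

A wall is the centralizer of a torus, hence of a commutative semisimple subalgebra $E\subset D$. Its connected center is the torus of $E^\times$ modulo scalars. By the proof of Lemma \ref{center} this torus is anisotropic, so $E$ is a field and its degree divides $n$. The degree is not $n$, since a wall is not a torus. So for prime $n$ the only wall is $\G$, and $d=n-1$. Now apply Proposition \ref{upper}.
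\qed

\section{Geometric interpretation}\label{geom}

Suppose that there is a wall of rank one, and let $H_1,\dots,H_\kappa$ represent the classes of exponent $\delta$. Each $\Ga_{H_i}\bs X_{H_i}$ is a totally geodesic immersed submanifold of $\Ga\bs X$ of finite volume and positive codimension. Let $\mu_i$ be the image in $\Ga\bs X$ of its normalized volume. For a periodic flat $F$ let $\mu_F$ be the image of the normalized volume of $\Ga_F\bs F$. The flats, ordered by volume, do not become equidistributed in $\Ga\bs X$. Instead we have

\begin{proposition}
All but an exponentially small proportion of the periodic flats of volume at most $V$ lie in a conjugate of one of $H_1,\dots,H_\kappa$. For every bounded continuous function $f$ on $\Ga\bs X$,
$$
\lim_{V\to\infty}\frac1{N(V)}\sum_{[F],\ \vol(F)\le V}\int f\,d\mu_F
=\frac1\kappa\sum_{i=1}^\kappa\int f\,d\mu_i .
$$
\end{proposition}

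\prf
The first claim is Theorem \ref{first} with $\eta$ slightly smaller than $\delta$. By Lemma \ref{finite} only finitely many classes of flats lie in more than one wall of exponent $\delta$. By Proposition \ref{pgt} each $H_i$ accounts in the limit for the proportion $1/\kappa$.

The manifold $\Ga_{H_i}\bs X_{H_i}$ fibers over $M_{H_i}$ in flat tori of constant volume. Let $f_i$ be the function on $M_{H_i}$ obtained by averaging $f$ over the fibers. If $F$ is the flat over a closed geodesic, then $\int f\,d\mu_F$ is the mean of $f_i$ along that geodesic. Further, $\int f\,d\mu_i$ is the mean of $f_i$ over $M_{H_i}$. The second claim now follows from Proposition \ref{pgt}.
\qed

\end{document}
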